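\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\load}{load}

\title{Tight Space Bounds for Adversarially Robust $(k,z)$-Clustering}
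\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed real $z\ge1$, we give an adversarially robust algorithm for
dynamic geometric streams in $\R^d$ that $(1+\eps)$-approximates the
$(k,z)$-clustering cost of all center sets using
\[
 \tO\Bigl(kd\,\eps^{-2}\min\{\eps^{-1},k^{1/z}\}^{\max\{z-2,0\}}\Bigr)
\]
bits. For $k$-Median and $k$-Means this is $\tO(kd\eps^{-2})$. The previous
bounds were $\tO(kd\poly(\eps^{-1}))$ for these two problems and
$\tO(kd^z\eps^{-O(z)})$ for larger integers $z$ [Guo, Jiang, Krauthgamer,
Woodruff, Xie, and Zhou, 2026]. Our bound also improves on the best known
compression of a static dataset. We prove that it is optimal up to
polylogarithmic factors, even for static data, whenever $k\ge2$, $\eps$ is
below a constant, and $d=\Omega(\log(1/\eps))$.
\end{abstract}

\section{Introduction}

In Euclidean $(k,z)$-clustering, a set $C\subseteq\R^d$ of at most $k$ centers
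is evaluated on a dataset $P$ by
\[
 \cost(P,C):=\sum_{x\in P}\dist(x,C)^z .
\]
The cases $z=1$ and $z=2$ are $k$-Median and $k$-Means. We study this objective
in dynamic geometric streams~\cite{Ind04}, where $P$ is a multiset in
$[\Delta]^d$ that undergoes $m$ insertions and deletions. An algorithm is
\emph{adversarially robust}~\cite{BJWY22} if it stays correct when every update
is chosen after seeing all earlier outputs.

Guo, Jiang, Krauthgamer, Woodruff, Xie, and Zhou~\cite{GJK26} recently gave the
first robust $(1+\eps)$-approximation in this model. Their main theorem uses
$\tO(kd\poly(\eps^{-1}))$ space for $z\in\{1,2\}$ and $\tO(kd^z\eps^{-O(z)})$
space for integers $z>2$. This leaves open whether the dependence on $d$ can be
linear for every $z$, and what the right dependence on $\eps$ is. The second
question was open even for static data~\cite{ZTHH25}. We answer both.

\subsection{Results}

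As in~\cite{GJK26}, the algorithm reports a data structure for the whole cost
function.

\begin{definition}[$\eps$-Oracle]
A function $\widehat\cost$ is an \emph{$\eps$-oracle} for $P$ if
$\widehat\cost(C)\in(1\pm\eps)\cost(P,C)$ for all $C\subseteq\R^d$ with
$1\le|C|\le k$.
\end{definition}

Throughout, $z\ge1$ is a fixed real number, $N:=2mkd\Delta/\eps$, and $\tO$
hides a power of $\log N$ that depends only on $z$. We write
\[
 \kappa:=\min\{\eps^{-1},k^{1/z}\}^{\max\{z-2,0\}} .
\]
Thus $\kappa=1$ for $z\le2$, and
$\kappa\eps^{-2}=\min\{\eps^{-z},k^{1-2/z}\eps^{-2}\}$ for $z>2$.

\begin{theorem}\label{thm:main}
For all $k,d\ge1$ and $0<\eps<1$, there is an adversarially robust algorithm for
dynamic geometric streams that uses $\tO(kd\kappa\eps^{-2})$ bits and, with
probability $1-1/\poly(N)$, reports an $\eps$-oracle after every update.
\end{theorem}

Minimizing the oracle over a grid gives a $(1+O(\eps))$-approximate center set
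in the same space. Like the main algorithm of~\cite{GJK26}, ours takes time
exponential in $kd$.

\begin{theorem}\label{thm:lower}
There are constants $c_z,\eps_z>0$ such that the following holds for $k\ge2$,
$\eps\le\eps_z$ and $d\ge c_z\log(1/\eps)$. Every encoding of sets
$P\subseteq[\Delta]^d$ that yields an $\eps$-oracle with probability at least
$1/2$ uses $\Omega(kd\kappa\eps^{-2}/\log^{O(z)}(1/\eps))$ bits in the worst
case, already for $|P|,\Delta\le\poly(kd/\eps)$.
\end{theorem}

Some restriction on $k$ and $d$ is needed here. For $1$-Means the first two
moments give an exact oracle, and for $d=1$ an oracle can be stored in
$\tO(k/\eps)$ bits by rounding to exponential grids around optimal centers.

\begin{table}[t]
\centering
\caption{Space for an $\eps$-oracle, omitting polylogarithmic factors}
\label{tab}
\begin{tabular}{llll}
\toprule
setting & exponent & bits & reference\\
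\midrule
static & all $z$ &
 $d\min\{k^{\frac{2z+2}{z+2}}\eps^{-2},k\eps^{-z-2}\}$ & \cite{ZTHH25}\\
insertion-only & all $z$ & $kd\eps^{-\max\{4,z+2\}}$ & \cite{WWXZ26}\\
dynamic, oblivious & $z=1$ & $kd^4\eps^{-2}$ & \cite{BFL17}\\
dynamic, adaptive & $z=1,2$ & $kd\poly(\eps^{-1})$ & \cite{GJK26}\\
dynamic, adaptive & integer $z>2$ & $kd^z\eps^{-O(z)}$ & \cite{GJK26}\\
dynamic, adaptive & all $z$ & $kd\kappa\eps^{-2}$ & Theorem~\ref{thm:main}\\
\midrule
static, lower bound & all $z$ & $kd\min\{\eps^{-2},d\}$ & \cite{ZTHH25}\\
static, lower bound & all $z$ & $kd\kappa\eps^{-2}$ & Theorem~\ref{thm:lower}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Comparison with Prior Results.}
The two theorems show that streaming, deletions and adaptivity together cost only
polylogarithmic factors over static compression; see Table~\ref{tab}. Zhu, Tian,
Huang, and Huang~\cite{ZTHH25} showed that storing a coreset, at $\tO(d)$ bits
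per point, is optimal for constant $k$ and large $d$. They asked whether this
persists for large $k$. The optimal coreset size is now known to be
$\tilde\Theta(\min\{k^{(2z+2)/(z+2)}\eps^{-2},k\eps^{-z-2}\})$
\cite{HLW24,HHLX26}, so Theorem~\ref{thm:main} gives a negative answer. For
example, when $k\ge\eps^{-4}$, a coreset for $k$-Means may need about
$k\eps^{-4}$ points, whereas $\tO(kd\eps^{-2})$ bits always suffice.

\subsection{Technical Overview}

Fix an upper bound $\Lambda$ on the optimum, and consider the part of the cost
that arises at one distance scale $D$. We write the frequency vector as a sum of
$\tO(k)$ signed \emph{pieces}. A typical piece has mass $O(w)$ and lies within
distance $r$ of a known anchor, where $wr^z\approx\Lambda/k$. A variance
calculation shows that $S=d\kappa\eps^{-2}$ samples per piece suffice, provided
that the pieces far from the query have total weight comparable to the
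\emph{current} mass far from the query. There are two difficulties. We can afford
only $\tO(1)$ bits per sample, and the proviso has to survive adaptive deletions.

\paragraph{New Technique: Multilevel Dimension Reduction.}
Estimating a distance within $1\pm\eps$ takes about $\eps^{-2}$ projected
coordinates. However, the estimates obtained from $4^j$ and from $4^{j-1}$
coordinates differ by only about $2^{-j}$. Their average difference can therefore
be estimated from $S4^{-j}$ samples, which occupy $\tO(S)$ bits. We sum these
differences over $j$. This is the multilevel Monte Carlo principle of Heinrich
and Giles~\cite{Hei01,Gil08}, applied to the target dimension. Every sample uses
its own projections.

\paragraph{New Technique: Holding and Releasing.}
Following~\cite{GJK26}, we cut the stream into dyadic blocks, with a separate
clock for each $\Lambda$, and use a block's sketch only after the block ends. The
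trouble is that mass inserted in one block and deleted in the next contributes
noise to both, although it no longer contributes to the cost. In~\cite{GJK26}
this noise is controlled by a reference vector that matches all moments of degree
below $z$, and this is the source of the factor $d^z$.

We remove the deleted mass instead. The heavy part of the space is divided into
regions of diameter less than $D$, and the algorithm runs once for each guess $M$
of the mass of a region. If a block ends with weight much larger than $M$ in some
region, it \emph{holds} the responsible cells. This means that it keeps absorbing
their updates and hides them from later blocks. When the mass of the region falls
to $M$, the block \emph{releases} these cells and describes their net content
with sketches that have not been used yet. At query time, each region uses the
guess that fits its current mass.

\paragraph{Lower Bound.}
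We attach $\Theta(d)$ bits to each vertex of a Boolean cube. Two centers isolate
a slice of the cube, and a derivative of the cost reveals the sum of the attached
vectors over that slice. A large eigenspace of the slice matrix then exposes a
noticeable fraction of the bits. The spectral idea is due to Li, Wang, and
Woodruff~\cite{LWW21}. Li~\cite{Li26} combined it with attached data and
derivative estimates to prove a lower bound for subspace sketches. The factor
$\kappa$ comes from moving the centers of a few clusters far away, as
in~\cite{HLW24,HHLX26}.

\subsection{Related Work}

Hu, Huang, Li, and Xu~\cite{HHLX26} showed that the optimal \emph{number of
points} in a coreset for metrics of doubling dimension $d$ is
$\tilde\Theta(kd\kappa\eps^{-2})$, building on~\cite{CSS21}. The variance
calculation in Section~\ref{sec:main} follows the same lines as theirs. In
$\R^d$, storing those points would cost another factor of $d$. Our
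decomposition into heavy and light cells descends from~\cite{FS05,BFL17}. A
multilevel estimator over sketch sizes was studied for least squares
in~\cite{HGN26}. The first robust algorithm for $k$-Median with deletions, with
approximation ratio $O(d\log\Delta)$, is due to Gribelyuk et al.~\cite{GLW26}.
Their robust norm estimator is used in~\cite{GJK26} but is not needed here.

\section{Preliminaries}

Let $\cX=[\Delta]^d$, and let $\mu_t\in\mathbb Z_{\ge0}^{\cX}$ be the frequency
vector after $t$ updates. Its optimal cost is $\opt(\mu_t)$. For a vector $v$ and
a set $X$, we write $v|_X$ for the restriction, $v(X)=\sum_{x\in X}v_x$, and
$|v|(X)=\sum_{x\in X}|v_x|$. We use the model of~\cite{GJK26}, which has
read-only access to the query and $O(1)$ registers for real arithmetic. Stored
random bits count toward the space. All scales and weights lie between
$1/\poly(N)$ and $\poly(N)$. An event holds \emph{w.h.p.}\ if it fails with
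probability at most $N^{-c}$, where the constant $c$ can be made as large as we
wish. We use only $\poly(N)$ such events.

\begin{fact}[\cite{CW09}]\label{fact:jl}
For $0<\eta\le1/2$, let $G$ be a suitably scaled matrix with $O(\eta^{-2}\log N)$
rows and $O(\log N)$-wise independent sign entries. For fixed $x,y\in\R^d$,
w.h.p.\ $|\ip{Gx}{Gy}-\ip xy|\le\eta\|x\|\|y\|$.
\end{fact}

We call $G$ an \emph{$\eta$-projection}. Its seed has $\tO(1)$ bits, and $Gx$ is
described by $\tO(\eta^{-2})$ bits when $x\in\cX$.

\begin{fact}[\cite{KNW10}]\label{fact:norm}
There is a linear \emph{norm sketch} of $\tO(1)$ bits that, for a fixed integer
vector $v$ on $\cX$ with $\|v\|_1\le m$, w.h.p.\ returns a number in
$[\|v\|_1,2\|v\|_1]$.
\end{fact}

Here the points are first replaced by random fingerprints of $O(\log N)$ bits.

\paragraph{Sealed Sketches.}
Every sketch has its own random bits. It is \emph{sealed} as long as nothing
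outside it depends on these bits or on its contents. It is \emph{opened} at most
once, and its guarantee concerns only the updates received until then. A sketch
may contain other sketches, which can remain sealed when it is opened. An
execution has the same distribution as one that stores the input of each sealed
sketch exactly and draws the random bits at the moment of opening. Hence
\emph{a guarantee for fixed inputs holds conditionally on the entire history up
to the opening}, whatever the adversary does.

\section{Multilevel Dimension Reduction}\label{sec:piece}

Fix a scale $D>0$ and put $S:=\lceil d\kappa\eps^{-2}\rceil$. Define
\[
 \phi_D(s):=\min\{\max\{s,D\},2D\}^z-D^z,\qquad F_C(x):=\phi_D(\dist(x,C)).
\]
The function $\phi_D$ vanishes on $[0,D]$, is $O(D^{z-1})$-Lipschitz, and is
constant on $[2D,\infty)$. Its sum over all powers of two $D$ is $s^z$.

\begin{definition}[Piece]
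Suppose that each point carries a label of $\tO(1)$ bits. A \emph{piece of weight
$w$} is a vector $\xi$ obtained from an integer vector $v$ with $\|v\|_1\le8w$ by
keeping the points whose labels satisfy some condition. An \emph{anchored} piece
comes with an anchor $a\in\cX$ and a radius $r\le D/2$ such that
$\supp\xi\subseteq B(a,r)$. Its \emph{baseline} is $F^0_C:=F_C(a)$. A
\emph{diffuse} piece has no anchor, radius $r:=D$, and baseline $F^0_C:=0$.
\end{definition}

\begin{lemma}[Piece sketch]\label{lem:piece}
For every $w$ there is a linear sketch of $v$ with $\tO(S)$ bits that, when
opened with the condition, anchor and radius of a piece $\xi$, yields a number
$\hat m$ and a function $R$ with the following properties.
\begin{enumerate}[(i)]
\item W.h.p., $|\hat m-\xi(\cX)|\le\eps w$.
\item For each fixed center set $C$, we have
$|\E R(C)-\ip\xi{F_C-F^0_C}|=O(\eps wD^z)$, and $R(C)-\E R(C)$ is subgaussian
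with variance proxy $\tO(w^2r^2D^{2z-2}/S)$.
\end{enumerate}
\end{lemma}

The proof needs a sampler whose space is linear in the length of the names of
the coordinates. We obtain one from the recursive sketch of Braverman and
Ostrovsky~\cite{BO10} and the bit tests of Cormode and
Muthukrishnan~\cite{CM05}.

\begin{lemma}\label{lem:sparse}
Given $b$ and $w$, there is a linear sketch of $\tO(b)$ bits for integer vectors
$v$ on $\{0,1\}^b$ with the following guarantee. If $\|v\|_1\le w$, it returns a
vector $\tilde v$ with $\tO(1)$ nonzero entries such that
$\|\tilde v\|_1=\tO(w)$ always, $\|\E\tilde v-v\|_1\le N^{-c}w$, and w.h.p.\
$\supp\tilde v\subseteq\supp v$.
\end{lemma}

\begin{proof}
We may assume $w\ge1$, as otherwise $v=0$. Let $J=\lceil\log_2w\rceil+3$ and
$\theta_j=2^{-j}w$. Draw independent functions
$h_1,\dots,h_J:\{0,1\}^b\to\{0,1\}$, each $O(\log N)$-wise independent, and let
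$X_j=\{x:h_1(x)=\dots=h_j(x)=1\}$ for $0\le j\le J$. The sum
$\sum_{x\in X_j}\min\{1,|v_x|/\theta_j\}$ has mean at most $1$. By the Chernoff
bound for limited independence, it is $O(\log N)$ w.h.p.

For each $j$, keep two independent tables for $v|_{X_j}$. Each has $O(\log N)$
rows, and each row hashes the names pairwise independently into $O(\log N)$
buckets. For a fixed name and row, with probability $0.9$ the other coordinates
in its bucket have total magnitude at most $\theta_j/4$. A bucket of the first
table stores, for each bit position and bit value, the sum of its coordinates
whose names have that bit. It proposes the name formed by choosing, in every
position, the sum of larger magnitude. W.h.p.\ every $x\in X_j$ with
$|v_x|>\theta_j/2$ is proposed. The second table stores bucket sums. Their
medians are integers that w.h.p.\ estimate $v|_{X_j}$ within $\theta_j/4$ at all
proposed names. Let $u_j$ consist of the estimates of magnitude at least
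$\theta_j$. Then w.h.p.\ $u_j$ has $O(\log N)$ nonzero entries, all in
$X_j\cap\supp v$, and $|u_j(x)-v_x|\le2\theta_j$ on $X_j$. In particular,
$u_J=v|_{X_J}$.

With products taken coordinatewise, put
\[
 \tilde v:=u_0+\sum_{j=1}^J2^j(u_j-h_ju_{j-1}).
\]
Since $h_j$ is independent of $u_{j-1}$, the expectation telescopes to
$\E[2^Ju_J]$, while $\E[2^Jv|_{X_J}]=v$. W.h.p.\ each summand has $O(\log N)$
nonzero entries, of magnitude at most $6w$. If the resulting bound on
$\|\tilde v\|_1$ is violated, return $0$. All these vectors have norm at most
$\poly(N)$, so the failure events change the expectation by at most $N^{-c}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:piece}]
For (i), apply Lemma~\ref{lem:sparse} to the labels $\tO(\eps^{-2})$ times,
average, and use Hoeffding's inequality. We turn to (ii).

\paragraph{One Projection.}
Given an $\eta$-projection $G$, define an estimate $\hat d(x,c)$ of $\|x-c\|$ that
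depends on $x$ only through $Gx$. If the piece is anchored and $\|a-c\|\ge2r$,
let
\[
 \hat d(x,c)^2:=\max\bigl\{0,\ \|G(x-a)\|^2+2\ip{G(x-a)}{G(a-c)}+\|a-c\|^2\bigr\}.
\]
Otherwise let $\hat d(x,c):=\|G(x-c)\|$. Put
$F^G_C(x):=\phi_D(\min_{c\in C}\hat d(x,c))$. We claim that for each
$x\in\supp\xi$, w.h.p.
\begin{equation}\label{eq:one}
 |F^G_C(x)-F_C(x)|=O(\eta rD^{z-1}).
\end{equation}
In the first case, $\hat d^2$ has error at most $\eta(r^2+2r\|a-c\|)$ and
$\|x-c\|\ge\|a-c\|/2$, so $\hat d$ has error at most $5\eta r$. If the piece is
anchored and $\|a-c\|<2r$, the error is at most $\eta\|x-c\|\le3\eta r$. For a
diffuse piece all distances have relative error at most $\eta$. This changes
$\phi_D$ by $O(\eta D^z)$, and does not change it when $\dist(x,C)\ge4D$. This
proves~\eqref{eq:one}. Note also that $|F^0_C-F_C(x)|=O(rD^{z-1})$.

\paragraph{The Levels.}
Let $1\le j\le\lceil\log_2(1/\eps)\rceil$. A trial at level $j$ draws a
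$2^{-j}$-projection $G$ and a $2^{-j+1}$-projection $G'$. For $j=1$ we omit $G'$
and use $F^0_C$ in place of $F^{G'}_C$. The trial applies
Lemma~\ref{lem:sparse} to the image of $v$ under
$x\mapsto(\text{label}(x),Gx,G'x)$, whose names have $\tO(4^j)$ bits. For each
returned name whose label satisfies the condition, it evaluates $F^G_C-F^{G'}_C$
and clips the result to the bound $O(2^{-j}rD^{z-1})$ given by~\eqref{eq:one}.
The value of the trial is the sum of these numbers, weighted by $\tilde v$.
Average $\lceil S4^{-j}\rceil$ independent trials at level $j$, and let $R(C)$ be
the sum of these averages.

Each level uses $\tO(S+4^j)=\tO(S)$ bits. Up to an error of $N^{-c}wD^z$ from
clipping and sampling, the expectations telescope to $\ip\xi{\E F^G_C-F^0_C}$,
where $G$ is a projection of the last level. So~\eqref{eq:one} bounds the bias. A
trial at level $j$ has magnitude $\tO(2^{-j}wrD^{z-1})$. By Hoeffding's lemma,
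each level contributes $\tO(w^2r^2D^{2z-2}/S)$ to the variance proxy.
\end{proof}

\section{Decomposing a Fixed Vector}\label{sec:tree}

Fix $f>0$ and $0<\rho\le D/4$, and put $w_0:=f/\rho^z$. Let $X_1,\dots,X_p$ be
disjoint subsets of $\cX$, called \emph{parts}, in which the algorithm can test
membership. For a nonnegative integer vector $\lambda$ on the parts with
$\|\lambda\|_1\le\poly(N)$, define the facility-location cost
\[
 \Phi(\lambda):=\sum_{i=1}^p\ \min_{A\subseteq\R^d}
 \Bigl(|A|+\frac1f\sum_{x\in X_i}\lambda_x\min\{\dist(x,A),\rho\}^z\Bigr),
\]
where $A$ may be empty.

\paragraph{The Hierarchy.}
Draw a $\frac12$-projection $G$, with $\tilde d=O(\log N)$ rows. Enclose $G\cX$
in a randomly shifted cube whose side is $\poly(N)$ and exceeds $\rho$. Halve the
cube repeatedly, one coordinate at a time in cyclic order. This gives each part a
binary tree, whose \emph{nodes} are the sets
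$\{x\in X_i:Gx\text{ lies in a given box}\}$. If the box of node $u$ has longest
side $\sigma$, put
\[
 r_u:=4\sqrt{\tilde d}\,\sigma,\qquad w_u:=f/\min\{r_u,\rho\}^z .
\]
We call $w_u$ the weight of $u$, and say that $u$ is \emph{fine} if $r_u\le\rho$.
Nodes that are not fine, including the roots, have weight $w_0$. From a parent to
a child the weight grows by a factor in $[1,2^z]$. We stop when the nodes are
fine and have weight above $m$, so there are $H=O(\log^2N)$ depths. The label of
a point is its deepest node. Define
\[
 \load(\lambda):=\sum_u\min\{1,\lambda(u)/w_u\},
\]
which is monotone and subadditive in $\lambda$.

\begin{lemma}\label{lem:load}
For a fixed $\lambda$, with probability at least $0.9$,
$\load(\lambda)=\tO(\Phi(\lambda))$.
\end{lemma}

\begin{proof}
Take an optimal $A$ for each part. W.h.p.\ $G$ at most doubles the distance from
each support point to its nearest point of $A$; fix such a $G$. Consider a depth
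with parameters $\sigma,r,w$, and let $\delta=\min\{r,\rho\}/(16\tilde d^{3/2})$.
The points farther than $\delta$ from their set $A$ have total mass at most
$f\Phi(\lambda)/\delta^z=\tO(w\Phi(\lambda))$. The other points project into
cubes of side $4\delta\le\sigma/\tilde d$ around the points of $GA$. Each such
cube meets $(1+O(1/\tilde d))^{\tilde d}=O(1)$ boxes in expectation over the
shift. Sum over the depths and apply Markov's inequality.
\end{proof}

\begin{lemma}[Tree sketch]\label{lem:tree}
For every capacity $K$ there is a linear sketch of $\tO(KS)$ bits for integer
vectors $v$ on the parts with $\|v\|_1\le m$. When opened, it either aborts or
returns a forest of at most $2K$ nodes, which contains all roots and both
children of each of its internal nodes. W.h.p.\ it does not abort if
$p+\load(|v|)\le K$, and the following hold whenever it does not abort.
\begin{enumerate}[(a)]
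\item Internal nodes satisfy $|v|(u)>3w_u$, and leaves satisfy $|v|(u)\le8w_u$.
\item Each non-root node $u$ comes with an anchor $a_u\in\supp v$ that lies in
its parent. All points of $\supp v$ in that parent are within distance $r_u$ of
$a_u$.
\item Each node comes with an estimate of $v(u)$ with error at most $w_u$.
\item Each node $u$ has \emph{buckets} that belong to no other node. A bucket
holds any prescribed number $\tO(1)$ of still sealed norm sketches and piece
sketches of weight $w_u$, all of one vector $v|_u+\zeta$ with $\zeta$ supported
outside $u$. Some bucket of $u$ has $\|\zeta\|_1\le w_u$. For each leaf, a bucket
with $\|v|_u+\zeta\|_1\le8w_u$ is identified.
\end{enumerate}
\end{lemma}

\begin{proof}
For each depth use $O(\log N)$ independent rows, each hashing the nodes pairwise
independently into $400HK$ buckets. A bucket receives the updates in its nodes.
Besides the sketches in (d), it has a counter and one more norm sketch. It also
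has, for every power of two $w\le4m$, $\tO(1)$ copies of Lemma~\ref{lem:sparse}
whose names are the points themselves. Since $d\le S$, a bucket takes $\tO(S)$
bits.

Build the forest depth by depth. Give each current node the buckets to which it
is the only current node hashed. If one of them has norm estimate at most $8w_u$,
make $u$ a leaf. Otherwise add its children. Abort if some node gets no bucket or
the forest exceeds $2K$ nodes.

The norm estimates are upper bounds, so every leaf has $|v|(u)\le8w_u$. Hence the
procedure can finish only if $\load(|v|)\le16HK$, and we assume this from now on.
The current nodes do not depend on the hash functions of their own depth. So for
each current node $u$ and each row, with probability at least $0.9$, the bucket
is given to $u$ and has $\|\zeta\|_1\le w_u$. W.h.p.\ this happens in a majority
of the rows. This proves (d), and the median counter gives (c). An internal node
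satisfies $2(|v|(u)+w_u)>8w_u$, which proves (a). In particular, the forest has
at most $p+2\load(|v|)$ nodes.

Let $u$ be internal. In each of its buckets, open the copies of
Lemma~\ref{lem:sparse} with the least $w$ that is at least the norm estimate.
W.h.p.\ they return only support points. In a bucket with $\|\zeta\|_1\le w_u$,
the node carries a constant fraction of $w$. Each copy then returns a point of
$u$ with probability $1/\tO(1)$, by the bounds on $\E\tilde v$ and
$\|\tilde v\|_1$. So w.h.p.\ we find such a point, and we use it as the anchor of
both children. Finally, w.h.p.\ $G$ contracts no distance in $\supp v$ by more
than a factor of $2$, which gives (b).
\end{proof}

\paragraph{From Nodes to Pieces.}
For a leaf $u$, define $\bar u:=u\cap B(a_u,r_u)$ if $u$ is fine, and $\bar u:=u$
otherwise. By (b), $\bar u$ contains $u\cap\supp v$. Moreover, if $u'$ is a fine
node and $u$ is a leaf in its subtree, then $\|a_u-a_{u'}\|\le r_{u'}$, so
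\begin{equation}\label{eq:contain}
 \bar u\subseteq B(a_{u'},2r_{u'}).
\end{equation}
A piece taken from a bucket of a node $u$ has weight $w_u$. We declare it
anchored at $a_u$ with radius $2r_u$ if $u$ is fine, and diffuse otherwise. In
particular, every leaf yields a \emph{leaf piece} $v|_u$.

We also record a bound on weights. Let $v'$ be any vector, and consider a search
that starts at a node $u_0$ and passes to the children of $u$ only when
$|v'|(u)>3w_u$. The nodes of one depth are disjoint, so
\begin{equation}\label{eq:search}
 \sum_{u\text{ visited}}w_u\le w_{u_0}+2^zH\,|v'|(u_0).
\end{equation}

\section{Robust Decomposition}\label{sec:robust}

Fix $\Lambda$ and $D$. Put $f:=\Lambda/k$ and $\rho:=D/(c_1\log N)$ for a large
constant $c_1$. Then $kw_0D^z=\tO(\Lambda)$, and every piece taken from a node
satisfies
\begin{equation}\label{eq:piececost}
 wr^z=\tO(\Lambda/k).
\end{equation}
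A piece is \emph{relevant} to $C$ if it is diffuse or its anchor satisfies
$\dist(a,C)\ge D/2$. The function $F_C$ vanishes on the support of every other
piece.

\begin{lemma}\label{lem:robust}
Suppose that some times $t$, all with $\opt(\mu_t)\le\Lambda$, are adaptively
declared \emph{checkpoints}. There is an algorithm with $\tO(kS)$ bits that
w.h.p.\ reports, at every checkpoint $t$, the opened sketches of $\tO(k)$ pieces
that satisfy~\eqref{eq:piececost} and sum to $\mu_t$. For every center set $C$,
their weights satisfy
\begin{equation}\label{eq:local}
 D^z\sum_{i\text{ relevant to }C}w_i=\tO\bigl(\cost(\mu_t,C)+\Lambda\bigr).
\end{equation}
Each piece, together with its anchor and radius, is determined before its sketch
is opened.
\end{lemma}

\subsection{The Algorithm}

\paragraph{Notation.}
Number the checkpoints consecutively, with time $0$ as checkpoint $0$. For
$n\ge1$, let $n^-$ be $n$ with its lowest nonzero binary digit cleared.
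\emph{Block} $n$ starts after checkpoint $n^-$, \emph{closes} at checkpoint $n$,
and is discarded at checkpoint $2n-n^-$. Its \emph{ancestors} are the blocks
$n^-,(n^-)^-,\dots$ of positive index. They are closed and present throughout
its life. At checkpoint $n$, the closed blocks are block $n$ and its ancestors.
Only $O(\log N)$ blocks exist at any time.

When a block closes, it creates \emph{regions}. These are subsets of $\cX$,
disjoint from each other and from the regions of its ancestors, and they are
discarded with the block. A point is \emph{free} for a block if it lies in no
region of an ancestor. The \emph{classes} are the numbers $M=2^iw_0$ for
$0\le i\le c_2\log N$, with $c_2$ a large constant. For each class $M$ and each
region $g$ of its own or of an ancestor, a closed block \emph{holds} a set
$Z\subseteq g$ until it \emph{releases} the pair $(M,g)$.

Every tree sketch below is run in $O(\log N)$ independent copies. Opening it
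means using the first copy that does not abort. The numbers
$K_0,K_1,K_2=\tO(k)$ are fixed in the analysis. At a checkpoint we discard,
close, release and report, in this order.

\paragraph{Algorithm: Updates.}
An update at $x$ \emph{reaches} a block in class $M$ if no ancestor currently
holds $x$ in class $M$. A block that has not yet closed \emph{takes} every update
that reaches it. Updates at free points go to its \emph{free sketch}, a tree
sketch of capacity $K_0$ that is shared by all classes and whose only part is the
set of free points. The other updates go to its \emph{class-$M$ sketch}, a tree
sketch of capacity $K_2$ whose parts are the regions of its ancestors. A closed
block takes an update in class $M$ only if the update reaches it and it currently
holds $x$ in that class.

\paragraph{Algorithm: Creating Regions.}
A closing block first opens its free sketch. The leaves that are not fine yield
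the \emph{stray} pieces of the block. The nodes of the forest at the first fine
depth are called \emph{cells}. We group the cells by region growing on their
anchors~\cite{AP90}, in rounds. Within a round, repeatedly pick an available
anchor $a$ and the least $i\ge0$ such that $B(a,6\rho(i+1))$ contains at most
twice as many available anchors as $B(a,6\rho i)$. Those in the smaller ball form
a group, and the others in the larger ball are postponed to the next round.

Each group defines the region $g:=\bigcup_u\bigl(u\cap B(a_u,2\rho)\bigr)$, where
$u$ ranges over its cells. The region has a counter $\hat m_g$. It starts as the
sum of the estimates from Lemma~\ref{lem:tree}(c) over these cells, and from then
on it counts all insertions and deletions in $g$.

\paragraph{Algorithm: Holding.}
Next the block opens its class-$M$ sketch for each $M$. For every pair $(M,g)$ it
now has a forest $T$. If $g$ is new, $T$ consists of the subtrees of the cells of
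$g$. Otherwise $T$ is the tree of the part $g$ in the class-$M$ sketch. Call a
depth \emph{crowded} if the leaves of $T$ at that depth have total weight above
$2^{z+2}M$. The leaves at crowded depths are \emph{held}, and
$Z:=\bigcup_{u\text{ held}}\bar u$. We have $Z\subseteq g$, by
\eqref{eq:contain} when $g$ is new. If there are $h$ held leaves, each satisfies
\begin{equation}\label{eq:held}
 w_u\ge M/h .
\end{equation}
When choosing a copy of the class-$M$ sketch, we also require that it have at
most $K_1$ held leaves in total.

The block opens the leaf pieces of $T$. It also starts a sealed \emph{overflow
sketch}, a tree sketch of capacity $\tO(h)$ whose parts are the sets $\bar u$ of
the held leaves. Every update that it later takes in $Z$ goes to the overflow
sketch. The update also goes to all buckets of the nodes of $T$ that contain the
point, where it is fed to one norm sketch and one piece sketch reserved for class
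$M$. Thus the vectors $\zeta$ of Lemma~\ref{lem:tree}(d) never change.

\paragraph{Algorithm: Releasing.}
At a checkpoint with $\hat m_g\le M$, all closed blocks that have not yet
released $(M,g)$ do so. For such a block, let $v^0$ be its vector on $g$ at
closing, let $e$ be the sum of the updates it has taken in $Z$ since, and let
$v=v^0+e$. The block stops holding $Z$ and opens the overflow sketch. If all
copies abort, the release \emph{fails}. Otherwise it searches $T$ from the top,
as follows. At a node $u$, open the reserved norm sketches, and call $u$
\emph{overloaded} if all their estimates exceed $8w_u$.
\begin{itemize}
\item If $u$ is not overloaded, choose a bucket whose estimate is at most $8w_u$,
and open its reserved piece sketch with the condition ``lies in a held leaf of
the subtree of $u$''. Emit this piece, which is $v|_{u\cap Z}$. Its radius is
valid by~\eqref{eq:contain}.
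\item If $u$ is overloaded and internal, continue with its children.
\item If $u$ is an overloaded held leaf, emit its old leaf piece $v^0|_u$. Also
open and emit the leaf pieces of the part $\bar u$ in the overflow sketch, which
sum to $e|_u$.
\end{itemize}
Nothing is done at an overloaded leaf that is not held. The emitted pieces sum to
$v|_Z$. Together with the leaf pieces of the leaves that are not held, they form
the block's \emph{list} for $(M,g)$. The list sums to $v$, and the block takes no
further updates in $g$ in class $M$.

\paragraph{Algorithm: Reporting.}
Report the stray pieces of all closed blocks. For each region $g$, consider the
classes $M$ for which the creator of $g$ and all later closed blocks have
successfully released $(M,g)$. Choose the class whose lists have the least total
weight, and report these lists.

\subsection{Proof of Lemma~\ref{lem:robust}}

Each sketch is sealed until the step that opens it, and different regions use
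different buckets. So Lemmas~\ref{lem:load} and~\ref{lem:tree} and
Fact~\ref{fact:norm} apply at every opening. We argue by induction over the
checkpoints, assuming that no earlier high-probability event has failed.

Let $B_1,\dots,B_q$ be the closed blocks, from oldest to youngest. Fix a class
$M$, and let $y_j$ be the sum of all updates taken so far by $B_1,\dots,B_j$ in
that class, with $y_0=0$. Every update up to the closing of $B_j$ is taken by
exactly one of these blocks. A later update is taken by exactly one of them if
one of them holds its point, and by none otherwise. Since held sets only shrink,
\begin{equation}\label{eq:snapshot}
 y_j(x)=\mu_{t'}(x)\ge0,
\end{equation}
where $t'$ is the closing time of $B_j$ or, if later, the last time at which one
of $B_1,\dots,B_j$ held $x$. At a checkpoint $t$, this gives $y_q=\mu_t$ in every
class.

For a region $g$ whose creator started at time $s$, define the \emph{slack}
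\[
 \beta_g:=\mu_s(g)+\sum_{u\text{ a cell of }g}w_u\ \ge w_0 .
\]
By Lemma~\ref{lem:tree}(b) and (c), $|\hat m_g-\mu_t(g)|\le\beta_g$ throughout
the life of $g$.

\begin{claim}[Regions]\label{clm:regions}
For a suitable $K_0=\tO(k)$, w.h.p.\ the free sketch can be opened. A region
together with the anchors of all pieces in its lists has diameter at most $D/4$.
Among the regions of the closed blocks, every ball of radius $\rho$ meets
$O(\log^2N)$, and $\sum_g\beta_g=\tO(kw_0)$.
\end{claim}

\begin{proof}
If the block runs from time $s$ to time $t$, its free sketch receives a
restriction of $\mu_t-\mu_s$. Optimal centers for these two vectors show that
its absolute value has $\Phi\le2k+2\Lambda/f=4k$. Lemmas~\ref{lem:load}
and~\ref{lem:tree} give the first assertion.

Region growing stops at $i=O(\log N)$, and each round groups at least half of the
remaining cells. The anchor of a piece lies in $g$ or is the anchor of a cell of
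$g$. So the diameter is $O(\rho\log N)\le D/4$. Anchors in different groups of
one round are more than $6\rho$ apart, and a ball of radius $\rho$ that meets $g$
has its center within $3\rho$ of the anchor of a cell of $g$. Hence it meets at
most one region per round and per block.

On the points that are free for a block, $\mu_s$ is the sum of the stray pieces
of its ancestors. Their total $\ell_1$ norm is $O(K_0w_0\log N)$. Also, the block
has at most $2K_0$ cells, each of weight at most $2^zw_0$. This bounds
$\sum_g\beta_g$.
\end{proof}

The input of a class-$M$ sketch depends on what the ancestors held. The next
claim shows that the capacities nevertheless do not grow from block to block.

\begin{claim}[Capacities]\label{clm:capacity}
There are $K_1,K_2=\tO(k)$ such that w.h.p.\ some copy of each class-$M$ sketch
does not abort and has at most $K_1$ held leaves.
\end{claim}

\begin{proof}
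Let the block run from time $s$ to time $t$, and let $v$ be the input of the
sketch. The ancestors that release $(M,g)$ strictly between these times all do so
at the same checkpoint $t_g$. Let $Y_g$ be the union of the sets they release.
Then $v_x$ equals $\mu_t(x)-\mu_{t_g}(x)$ on $Y_g$, is zero on points that are
still held, and equals $\mu_t(x)-\mu_s(x)$ on the rest of the parts. Hence, on
the parts,
\[
 |v|\le\lambda+\lambda',\qquad \lambda:=\mu_s+\mu_t,\qquad
 \lambda':=\sum_g\mu_{t_g}|_{Y_g},\qquad \lambda'(g)\le M+\beta_g .
\]
To bound $\Phi(\lambda)$, use in the part $g$ those optimal centers of $\mu_s$
and $\mu_t$ that are within $\rho$ of $g$. By Claim~\ref{clm:regions}, each
center is used $O(\log^2N)$ times. So $\Phi(\lambda)=\tO(k)$, with a bound that
does not involve $K_1$ or $K_2$.

To bound $\Phi(\lambda')$, let $h_g$ be the number of held leaves of the
ancestors for $(M,g)$, and use the anchors of the fine ones. A unit of mass in
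$\bar u$ contributes at most $1/w_u$, which is at most $\min\{h_g/M,1/w_0\}$
by~\eqref{eq:held}. Thus
\[
 \Phi(\lambda')\le\sum_g(2h_g+\beta_g/w_0)=\tO(K_1+k).
\]
By Lemma~\ref{lem:load}, with probability at least $0.8$ a copy has
$\load(\lambda)=\tO(k)$ and $\load(\lambda')=\tO(K_1+k)$. There are $p=\tO(k)$
parts. So for a suitable $K_2=\tO(K_1+k)$, w.h.p.\ such a copy does not abort.

It remains to count its held leaves. Consider a crowded depth, other than that of
the root, in the tree of $g$. Suppose the preceding depth has $n$ internal nodes,
each of weight $w$. The crowded depth has at most $2n$ leaves, of weight at most
$2^zw$ each, so $M/w<n/2$. By Lemma~\ref{lem:tree}(a), each of the $n$ nodes has
$\lambda(u)\ge w$ or $\lambda'(u)\ge w$. The second alternative holds for at most
$(M+\beta_g)/w\le n/2+\beta_g/w_0$ of them. If $n'$ of them satisfy the first
alternative, then $n\le2n'+2\beta_g/w_0$. Summing over regions and depths, the
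number of held leaves is at most
\[
 p+4\load(\lambda)+4H\sum_g\beta_g/w_0=\tO(k).
\]
This bound does not involve $K_1$, so we may define $K_1$ to be it.
\end{proof}

\begin{claim}[Releases]\label{clm:release}
If $M\ge\beta_g$, then w.h.p.\ every release of $(M,g)$ succeeds and produces a
list of total weight $\tO(M)$.
\end{claim}

\begin{proof}
Let $B_i$ be the creator of $g$. Its ancestors never hold a point of $g$, so
$y_{i-1}(g)\le\beta_g\le M$ by~\eqref{eq:snapshot}. Suppose $B_j$, with $j\ge i$,
releases $(M,g)$ at time $t$. Its ancestors release this pair no later, so
$y_{j-1}$ and $y_j$ do not change on $g$ after time $t$. On $Z$ we have
$y_j=\mu_t$, and $\mu_t(g)\le M+\beta_g\le2M$. On $g\setminus Z$, the vector
$v=y_j-y_{j-1}$ is the sum of the leaf pieces at depths that are not crowded.
These have total weight $O(HM)$. Hence $y_j(g)\le y_{j-1}(g)+O(HM)$. Induction on
$j$ and nonnegativity give
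\[
 |v|(g)\le y_j(g)+y_{j-1}(g)=\tO(M).
\]
A held leaf satisfies $|e|(u)\le|v|(u)+8w_u$. Using the center $a_u$ in the part
$\bar u$ when $u$ is fine, we get from~\eqref{eq:held} that
\[
 \Phi(|e|)\le\sum_{u\text{ held}}\Bigl(1+\frac{|e|(u)}{w_u}\Bigr)
 \le9h+\frac hM\,|v|(g)=\tO(h).
\]
So capacity $\tO(h)$ suffices for the overflow sketch, and w.h.p.\ the release
succeeds.

Every node still has a bucket with $\|\zeta\|_1\le w_u$, so an overloaded node
has $|v|(u)>3w_u$. The top nodes of $T$ have total weight at most $\beta_g$.
By~\eqref{eq:search}, all visited nodes together have weight $\tO(M)$. For an
overloaded held leaf $u$ we have $w_0\le|v|(u)$ and $|e|(u)\le4|v|(u)$.
By~\eqref{eq:search} again, its tree in the overflow sketch has weight
$O(H|v|(u))$, and these bounds sum to $\tO(M)$. The leaves that are not held add
$O(HM)$.
\end{proof}

\paragraph{Analysis: Correctness.}
Let $t$ be a checkpoint and $g$ a region, and let $M$ be the least class with
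$M\ge\mu_t(g)+\beta_g$. Then $\hat m_g\le M$, so all blocks concerned have
released $(M,g)$, successfully by Claim~\ref{clm:release}. The algorithm
therefore finds a class for $g$, and the reported lists for $g$ have total weight
$\tO(\mu_t(g)+\beta_g)$.

Recall that $y_q=\mu_t$ in every class, and that the stray pieces do not depend
on the class. So $\mu_t$ minus the stray pieces is supported on the regions, and
its restriction to $g$ is the sum of the lists for $g$, whichever class is
chosen. The reported pieces thus sum to $\mu_t$.

If a list for $g$ contains an anchored piece relevant to $C$, then by
Claim~\ref{clm:regions} all of $g$ is at distance at least $D/4$ from $C$. Such
regions satisfy $D^z\sum_g\mu_t(g)\le4^z\cost(\mu_t,C)$. The slacks and the
weights of the $\tO(k)$ diffuse pieces add up to $\tO(kw_0)=\tO(\Lambda/D^z)$.
This proves~\eqref{eq:local}.

\paragraph{Analysis: Space.}
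In each class, a block has at most $K_1+2K_0$ held leaves. So the capacities of
all tree sketches present, including the overflow sketches, add up to $\tO(k)$.
This bounds the number of pieces by $\tO(k)$ and the space by $\tO(kS)$.
Membership in regions and held sets is decided from the stored projections,
shifts, forests and anchors. \qed

\section{Main Theorem: Robust Streaming Algorithm}\label{sec:main}

We now prove Theorem~\ref{thm:main}. Let $\cN\supseteq\cX$ be a grid of
sufficiently small spacing $1/\poly(N)$ in $[-N,N]^d$. It supports
$2^{\tO(kd)}$ center sets. Let $\Lambda$ range over the powers of two from at
least $m(\sqrt d\Delta)^z$ down to at most $2^{-z}$. Let $D$ range over the powers
of two from at least the diameter of $\cN$ down to a value $D_{\min}$ with
$mD_{\min}^z\le\eps\Lambda$. We run Lemma~\ref{lem:robust} for each of these
$O(\log^2N)$ pairs $(\Lambda,D)$. Instances with the same $\Lambda$ share their
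checkpoints.

At a checkpoint for $\Lambda$, define
\[
 E_\Lambda(C):=\sum_D\ \sum_{i\text{ relevant to }C}
 \Bigl(\hat m_i\,F^0_{C,i}+\mathbf 1[r_i\ge\eps D]\,R_i(C)\Bigr).
\]
The inner sum is over the pieces reported for $(\Lambda,D)$. Here $F^0_{C,i}$ is
the baseline of piece $i$, and $\hat m_i,R_i$ come from Lemma~\ref{lem:piece}.

\begin{lemma}\label{lem:error}
W.h.p., as long as all checkpoints for $\Lambda$ satisfy
$\opt(\mu_t)\le\Lambda$, every such checkpoint and every center set
$C\subseteq\cN$ satisfy
$|E_\Lambda(C)-\cost(\mu_t,C)|=\tO(\eps)\cdot(\cost(\mu_t,C)+\Lambda)$.
\end{lemma}

\begin{proof}
The sum of $\ip{\mu_t}{F_C}$ over the scales $D$ differs from $\cost(\mu_t,C)$ by
at most $mD_{\min}^z\le\eps\Lambda$. So it suffices to treat one scale. Put
$W:=\Lambda+D^z\sum_iw_i$, where the sum is over the relevant pieces.
By~\eqref{eq:local}, it is enough to bound the error by $\tO(\eps W)$.

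\paragraph{Bias.}
For each piece, the error of $\hat m_iF^0_{C,i}$ and the bias of $R_i(C)$ are
$O(\eps w_iD^z)$. If $r_i<\eps D$, the omitted term $\ip{\xi_i}{F_C-F^0_{C,i}}$
obeys the same bound. These errors add up to $O(\eps W)$.

\paragraph{Variance.}
Let $I$ be the set of relevant pieces with $r_i\ge\eps D$, and let $\sigma_i^2$
be the variance proxy of $R_i(C)$. We have
\[
 w_i^2r_i^2D^{2z-2}=(w_iD^z)(w_ir_i^z)(D/r_i)^{z-2}
 =(w_iD^z)^{2-2/z}(w_ir_i^z)^{2/z}.
\]
By~\eqref{eq:piececost} and $\eps D\le r_i\le D$, the first form sums over $I$ to
$\tO(\eps^{-\max\{z-2,0\}}W^2/k)$. For $z>2$ we have $2-2/z\ge1$, so the second
form sums to $\tO(W^{2-2/z}(\Lambda/k)^{2/z})=\tO(k^{1-2/z}W^2/k)$. Therefore
\begin{equation}\label{eq:variance}
 \sum_{i\in I}\sigma_i^2=\tO\Bigl(\frac{\kappa W^2}{kS}\Bigr)
 =\tO\Bigl(\frac{\eps^2W^2}{kd}\Bigr).
\end{equation}

\paragraph{Robustness.}
Both $C$ and $I$ may depend on the opened sketches, so we take a union bound over
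both. Number the at most $\poly(N)$ piece sketches of this instance in the order
in which they are opened. Fix $C$, a set $I$ of $\tO(k)$ numbers, and a power of
two $V$ between $1/\poly(N)$ and $\poly(N)$. Let $Y_i$ be $R_i(C)$ minus its
expectation given the history before the $i$-th opening. Set $Y_i=\sigma_i=0$ if
there is no such opening or its input is not a valid piece. Given that history,
$\sigma_i$ is determined and $Y_i$ is subgaussian with variance proxy
$\sigma_i^2$. So for every real $\theta$, the partial products over $I$ of
$\exp(\theta Y_i-\theta^2\sigma_i^2/2)$ form a supermartingale. It follows that,
for every $b>0$,
\[
 \Pr\Bigl[\Bigl|\sum_{i\in I}Y_i\Bigr|\ge\sqrt{2bV}\ \text{ and }\
 \sum_{i\in I}\sigma_i^2\le V\Bigr]\le2e^{-b}.
\]
There are $2^{\tO(kd)}$ triples $(C,I,V)$. With $b=\tO(kd)$, w.h.p.\ none of
these events occurs. By~\eqref{eq:variance}, the actual set $I$ then satisfies
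$|\sum_{i\in I}Y_i|=\tO(\eps W)$.
\end{proof}

Assume without loss of generality that $\eps\le1/8$. Run the construction with an
accuracy smaller than $\eps$ by a polylogarithmic factor, so that the error in
Lemma~\ref{lem:error} is at most $\eps(\cost(\mu_t,C)+\Lambda)$.

\paragraph{Algorithm: Choosing Checkpoints.}
After each update, start with the largest $\Lambda$, for which
$\opt(\mu_t)\le\Lambda$ always holds. Declare a checkpoint for $\Lambda$, and
minimize $E_\Lambda$ over the center sets in $\cN$ by enumeration. If the minimum
is at most $\Lambda/4$, then
$\opt(\mu_t)\le(1/4+\eps)\Lambda/(1-\eps)\le\Lambda/2$, and we repeat with
$\Lambda/2$. By induction, every declared checkpoint is valid. If the minimum
exceeds $\Lambda/4$, we stop. In that case every center set in $\cN$ has cost at
least $\Lambda/9$. So $E_\Lambda$ has relative error at most $10\eps$ on these
center sets, and $|\supp\mu_t|>k$.

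\paragraph{Algorithm: Answering Queries.}
The remaining steps are as in~\cite{GJK26}. If $|\supp\mu_t|>k$, then two
distinct points of $\cX$ share a center, so every center set has cost at least
$2^{1-z}$. Hence, if the loop passes the smallest $\Lambda$, the vector $\mu_t$
has at most $k$ nonzero entries. For this case we identify $\cX$ with a subset of
a prime field of size $\Theta(m+\Delta^d)$, larger than $m$, and maintain
$\sum_x\mu_t(x)x^i$ for $0\le i<2k$. These $\tO(kd)$ bits determine $\mu_t$, and
we answer exactly.

Otherwise, let $C\subseteq\R^d$ be a query. Every data point has norm at most
$\eps N/2$. If all centers have norm above $N$, return
$\|\mu_t\|_1\dist(0,C)^z$, which has relative error $O(\eps)$. If not, discard
the centers of norm above $N$, round the others to $\cN$, and evaluate
$E_\Lambda$. Discarding changes each distance by a factor $1+O(\eps)$. Rounding
changes $\cost^{1/z}$, which is at least $1/2$, by at most $\eps$. So we have an
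$O(\eps)$-oracle. The total space is $\tO(kS)=\tO(kd\kappa\eps^{-2})$, and
rescaling $\eps$ proves Theorem~\ref{thm:main}. \qed

\section{A Matching Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\ell=\lceil\log_2(1/\eps)\rceil$. For $z\le2$ put $T=1$. For $z>2$, let $T$
be the largest power of two with $T\le\max\{1,k/3\}$ and
$T^{1/z}\le1/(\eps\ell^8)$. Write $T=2^h$ and $\tau=T^{1/z}$. Let $b\ge4$ be the
largest multiple of $4$ with $2^b\le16/(\eps\tau\ell^8)^2$, and let $n=2^b$. Then
$h,b=O(\ell)$ and
\begin{equation}\label{eq:n}
 \ell^{-8}\le\eps\tau\sqrt n\le4\ell^{-8}.
\end{equation}
Let $q=\lfloor k/(3T-1)\rfloor\ge1$, so that $qT=\Theta(k)$. Let $d'$ be the
largest square that is at most $d/2$. By the assumption on $d$, we may work in
$\R\times\R^h\times\R^b\times\R^{d'}\times\R\times\R\subseteq\R^d$.

\paragraph{Construction.}
Put $Q:=b^2h+b+2=O(\ell^3)$. There are $qT$ clusters, whose origins $o_j$ lie on
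the first axis with spacing $\lceil10\tau\sqrt Q\rceil$. Cluster $j$ has one
\emph{gadget} $\gamma=(j,\alpha)$ for each $\alpha\in\{\pm1\}^h$, so there are
$\Gamma:=qT^2$ gadgets. A gadget consists of the $n$ points
\[
 o_j+(0,\ b\alpha,\ x,\ u_{\gamma,x},\ 1,\ 0),\qquad x\in\{\pm1\}^b,
\]
where the vectors $u_{\gamma,x}\in\{\pm1/\sqrt{d'}\}^{d'}$ are arbitrary. Let
$U_\gamma$ be the $n\times d'$ matrix with these rows, and let
$U=(U_\gamma)_\gamma$ denote the instance. Each point is at squared distance $Q$
from its origin. Scaling by $\sqrt{d'}$ and translating places the instance in
$[\Delta]^d$ with $\Delta=\poly(kd/\eps)$.

\paragraph{Queries.}
Split the clusters into $T$ batches of $q$, and choose one batch to be
\emph{active}. Put a center at the origin of every other cluster. For each active
gadget choose $y_\gamma\in\{\pm1\}^b$ and a unit vector $v_\gamma\in\R^{d'}$.
Given $|s|\le1/2$ and $\theta\in\{\pm1\}$, this gadget gets the two centers
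$o_j+2\tau c$ with
\[
 c=(0,b\alpha,y_\gamma,sv_\gamma,0,*)\qquad\text{and}\qquad
 c=(0,b\alpha,0,0,\theta,*),
\]
where the last coordinate makes $\|c\|^2=Q$. The resulting set $C_{s,\theta}$ has
at most $q(T-1)+2qT\le k$ centers.

Every point is served within its own cluster. For a point $o_j+p$ of an active
cluster, the squared distance to $o_j+2\tau c$ is $(1+4\tau^2)Q-4\tau\ip pc$. For
the two centers of its own gadget, $\ip pc-b^2h$ equals
$\ip x{y_\gamma}+s\ip{u_{\gamma,x}}{v_\gamma}$ and $\theta$, respectively. For
the centers of other gadgets it is at most $-2b^2+b+1<-1$. Since
$\ip x{y_\gamma}$ is even, the point uses the first center if
$\ip x{y_\gamma}>\theta$ and the second center otherwise. Therefore
$\cost(U,C_{s,-1})-\cost(U,C_{s,1})$ equals
\[
 \psi_U(s):=\sum_{\gamma\text{ active}}\ \sum_{x\perp y_\gamma}
 \bigl(L-4\tau s\ip{u_{\gamma,x}}{v_\gamma}\bigr)^{z/2},
 \qquad L:=(2\tau-1)^2Q+4\tau(b+2),
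\]
plus a term that does not depend on $U$. Note that $L=\Theta(\tau^2Q)$ and
$L\ge24\tau$. Put $B:=qTnL^{z/2}$. Since $\tau^z=T$, the active and the inactive
clusters each contribute $O(B)$ to the cost of these queries.

\paragraph{Instances That Share an Oracle.}
Suppose that one function is an $\eps$-oracle for both $U$ and $U'$. Then
$\psi:=\psi_U-\psi_{U'}$ is $O(\eps B)$ in absolute value on $[-1/2,1/2]$. It is
also analytic and bounded by $O(B)$ on the complex disk $|s|\le3$. So its Taylor
polynomial of degree $\ell$ is $O(\eps B)$ on $[-1/2,1/2]$ as well. Markov's
inequality for polynomials gives $|\psi'(0)|=O(\ell^2\eps B)$.

Let $A$ be the $n\times n$ matrix with $A_{y,x}=\mathbf 1[x\perp y]$. Then
\[
 \psi'(0)=-2z\tau L^{z/2-1}\sum_{\gamma\text{ active}}
 \bigl\langle(A(U_\gamma-U'_\gamma))_{y_\gamma},\,v_\gamma\bigr\rangle .
\]
Let $y_\gamma$ index a longest row of $A(U_\gamma-U'_\gamma)$, and let $v_\gamma$
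point along that row. The longest rows of the $qT$ active gadgets then have
average length $O(\ell^2\eps nL/\tau)=O(\ell^5\eps\tau n)$. This holds for every
batch, so
\[
 \frac1\Gamma\sum_\gamma\|A(U_\gamma-U'_\gamma)\|_F=O(\ell^5\eps\tau n^{3/2}).
\]
The characters of the cube are eigenvectors of $A$. For those of degree $b/2$,
the eigenvalue is the coefficient of $X^{b/2}$ in $(1-X)^{b/2}(1+X)^{b/2}$, which
has absolute value $\binom{b/2}{b/4}\ge\sqrt n/b$. Let $\Pi$ be the orthogonal
projection onto their span, which has rank $\binom b{b/2}\ge n/b$.
By~\eqref{eq:n}, for small enough $\eps$,
\begin{equation}\label{eq:close}
 \frac1\Gamma\sum_\gamma\|\Pi(U_\gamma-U'_\gamma)\|_F
 =O(\ell^6\eps\tau n)=O(\ell^{-2}\sqrt n)\le\frac{\sqrt n}{4b}.
\end{equation}

\paragraph{Counting.}
Call $U$ \emph{good} if $\sum_\gamma\ip{\Pi U_\gamma}{U_\gamma}\ge\Gamma n/(2b)$.
For a uniformly random $U$, this sum has mean at least $\Gamma n/b$ and never
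exceeds $\Gamma n$. So at least a $1/(2b)$ fraction of the instances are good.
Fix the random bits of the encoding so that it succeeds on at least half of them.

Let $U$ be good and share an oracle with a fixed instance $U'$. Since
$\|U_\gamma\|_F=\sqrt n$, inequality~\eqref{eq:close} gives
$\sum_\gamma\ip{\Pi U'_\gamma}{U_\gamma}\ge\Gamma n/(4b)$. This is a linear form
in the signs of $U$, and its squared coefficients sum to at most $\Gamma n/d'$.
By Hoeffding's inequality, at most an $\exp(-\Gamma nd'/(32b^2))$ fraction of all
instances satisfy it. So the encoding takes at least
$\exp(\Gamma nd'/(32b^2))/(4b)$ different values. By~\eqref{eq:n}, its length is
\[
 \Omega\Bigl(\frac{\Gamma nd'}{b^2}\Bigr)
 =\Omega\Bigl(\frac{kd\,\tau^{z-2}}{\eps^2\ell^{18}}\Bigr)
 =\Omega\Bigl(\frac{kd\kappa}{\eps^2\ell^{O(z)}}\Bigr). \qedhere
\]
\end{proof}

\end{document}
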